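# Optimal delocalisation of eigenfunctions on Weil–Petersson random hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with high probability, normalised Laplace eigenfunctions on a Weil–Petersson random surface of genus $g$ have sup norm at most $(\log g)^{O(1)}/\sqrt g$. This holds for all eigenvalues in a bounded window, outside a shrinking neighbourhood of $1/4$. It proves the conjecture of Gilmore, Le Masson, Sahlsten and Thomas in every bounded window. Near $1/4$ we obtain a power saving. The proof resamples the surface by twisting along long simple closed geodesics that surround a given point.

## 1. Introduction

Let $\mathbb P_g$ be the Weil–Petersson probability measure on the moduli space $\mathcal M_g$ of closed hyperbolic surfaces of genus $g$. Let $\Delta\psi=\lambda\psi$ with $\|\psi\|_2=1$.

**Previous results.** Gilmore, Le Masson, Sahlsten and Thomas [GLST] proved that, with high probability,
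$$\|\psi\|_p\ll_{p,\lambda}(\operatorname{InjRad}(X)\log g)^{-1/2}$$
for $\lambda\ge\frac14$ and $p>2+4\beta$, where $\lambda_1\ge\frac14-\beta^2$. The spectral gap theorems of Anantharaman–Monk [AM] and Hide–Macera–Thomas [HMT] extend this to every fixed $p>2$. To my knowledge, this logarithmic decay is the best known in this model. It was conjectured in [GLST] that $\|\psi\|_\infty\ll(\log g)^{\alpha(\varepsilon)}/\sqrt g$ for $\lambda>\frac14+\varepsilon$.

For random degree $n$ covers of a fixed surface, Kim and Tao [KT] recently proved $\|\psi\|_\infty\ll_\lambda n^{-\alpha}$ for a small $\alpha>0$. They announce a plan to adapt their method to the Weil–Petersson model. Their general criterion gives an exponent below $1/160$.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Fix $E_0\ge1$. With $\mathbb P_g$-probability tending to $1$ as $g\to\infty$, the following hold for every normalised eigenfunction $\psi$ with eigenvalue $\lambda\le E_0$ and every $2\le p\le\infty$.*

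*(a) If $|\lambda-\frac14|\ge(\log g)^{-10}$, then*
$$\|\psi\|_p\le\left(\frac{(\log g)^{5000}}{\sqrt g}\right)^{1-2/p},$$
*and $\lambda$ has multiplicity at most $(\log g)^{10000}$.*

*(b) In all cases, $\|\psi\|_p\le g^{-c(1-2/p)}$.*

Hölder's inequality gives $\|\psi\|_p\ge(4\pi g)^{1/p-1/2}$, so (a) is sharp for every $p$ up to the power of $\log g$. It proves the conjecture in every bounded window, with an exponent independent of $\varepsilon$. For comparison, the multiplicity bound in [GLST] for $\lambda>\frac14$ is $g/(\log g)^{1-\alpha}$, for any $\alpha>0$. I do not claim uniformity as $E_0\to\infty$, nor a sharp exponent in (b).

**Method.** We prove a local law for the resolvent. The general plan, local resampling followed by a continuity argument in the spectral parameter, is that of Bauerschmidt–Huang–Yau [BHY] and Huang–Yau [HY] for regular graphs.

In place of edge switchings, we surround a point $x$ by a nearly ideal polygon whose sides lie on disjoint long simple closed geodesics. Twisting along these geodesics preserves the Weil–Petersson measure and attaches independent, typical parts of the surface to the sides. The error term in the resolvent at $x$ then becomes a sum of independent variables. The mean of this sum depends on the mesh of the polygon, whereas the resolvent does not. Comparing three meshes forces the error to be small.

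## 2. The local law

Write $X=\Gamma\backslash\mathbb H$, $\mathsf G=\mathrm{PSL}_2(\mathbb R)$ and $o=i$. Functions on $X$ are identified with their lifts. Implied constants depend only on $E_0$, and $g$ is large. Put $M=(\log g)^2$.

### Known inputs

Let $\mathcal G\subset\mathcal M_g$ be defined by the following conditions. Each holds with probability tending to $1$.

* **(G1)** $\lambda_1\ge1/500$ [Mir].
* **(G2)** The systole is at least $1/\log g$ [Mir, Theorem 4.2].
* **(G3)** For every $p\in\mathbb H$, the elements of $\Gamma$ moving $p$ by at most $\frac15\log g$ lie in one cyclic subgroup [MT].
* **(G4)** For every $r\ge\log\log g$, the points of injectivity radius at most $r$ have total area at most $e^{4r}$.

For (G4), Monk [Mo, Theorem 2] shows that the points of injectivity radius less than $r$ have area at most $e^rA$ with probability $1-O(re^{2r}/A)$. Take $A=e^{5r/2}$ and sum over integers $r$.

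By (G2) and (G3), for $X\in\mathcal G$,
$$\text{a ball of radius }\tfrac1{10}\log g\text{ contains }O(M)\text{ points of any }\Gamma\text{-orbit}.\tag{1}$$

Let $\mathcal G^+\supset\mathcal G$ be the set of surfaces satisfying (G2) and $\lambda_1\ge1/1000$. On $\mathcal G^+$, a unit ball contains $O(M)$ points of any orbit, by packing.

We use exponential mixing [Ra, Ma]. There is an absolute $\kappa\in(0,\frac12]$ such that, for $X\in\mathcal G^+$, $b\in\mathsf G$ and smooth $f_1,f_2$ on $\Gamma\backslash\mathsf G$,
$$\left|\int f_1(xb)f_2(x)\,dx-\frac{\int f_1\int f_2}{\operatorname{vol}(\Gamma\backslash\mathsf G)}\right|\ll e^{-\kappa d(o,bo)}\|f_1\|_{H^3}\|f_2\|_{H^3}.\tag{2}$$

We also use Wolpert's theorem [Wo]: the Weil–Petersson volume is Lebesgue measure in Fenchel–Nielsen coordinates.

### Parameters

Let $n$ be an integer with $(\log g)^{100}\le n\le g^{c_1}$, so that $M\le n^{1/50}$. Put
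$$\delta=n^{-13},\qquad L=n^5,\qquad T=(\log g)^2,$$
$$D=\tfrac12\log n,\quad R=100\log n,\quad W=10R,\quad r_0=\frac{4000}\kappa\log n,\quad r_1=\frac{5r_0}\kappa .$$
The absolute constant $c_1>0$ is chosen so that $r_1\le\frac1{100}\log g$.

Write $z=E+i\eta=s(1-s)$ with $\operatorname{Re}s>\frac12$. Fix $\eta_0\ge1$ such that $\operatorname{Re}s\ge\frac32$ when $\eta=\eta_0$ and $0\le E\le E_0$. We work in the connected set
$$\mathcal D=\{z:\ 0\le E\le E_0,\quad n^{90}/g\le\eta\le\eta_0,\quad|z-\tfrac14|\ge n^{-1/10}\}.$$

### Green's functions

The kernel of $(\Delta-z)^{-1}$ on $\mathbb H$ is
$$G_0(p,q)=c(s)\,\zeta^s\,{}_2F_1(s,s;2s;\zeta),\qquad\zeta=\frac{4\operatorname{Im}p\operatorname{Im}q}{|p-\bar q|^2},\qquad c(s)=\frac{\Gamma(s)^2}{4\pi\Gamma(2s)}.\tag{3}$$
At distance $d\ge1$, it and its derivatives are $O(e^{-d/2})$. Its imaginary part is bounded.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $K_0=\chi(d-R)G_0$. Let $G$ be the kernel of $(\Delta_X-z)^{-1}$, and set
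$$K(p,q)=\sum_{\gamma\in\Gamma}K_0(p,\gamma q),\qquad F=F_z=G-K .$$

**Theorem 2 (local law).** $\ \mathbb P_g\big(X\in\mathcal G\text{ and }\sup_{z\in\mathcal D}\|F_z\|_\infty>\delta\big)\le g^{-10}.$

Let $X\in\mathcal G$. The kernel $F$ is symmetric. In either variable it satisfies $(\Delta-z)F=-f$, where $f$ is the periodisation of a smooth kernel of size $O(e^{-R/2})$ supported in $R\le d\le R+1$. By (1), $f$ and its derivatives of any fixed order are $O(n^{-49})$. Elliptic estimates on $\mathbb H\times\mathbb H$ give
$$\|F\|_\infty\le\delta\quad\Longrightarrow\quad\|F\|_{C^3}\ll\delta.\tag{4}$$

By (1) we also have $|\operatorname{Im}K|\ll M$ and $\int_X|K(p,\cdot)|^2\ll MR$. Hence, if $\|F\|_\infty\le\delta$ and $(\psi_k)$ is an orthonormal eigenbasis,
$$\int_X|G(p,\cdot)|^2=\sum_k\frac{|\psi_k(p)|^2}{|\lambda_k-z|^2}=\frac{\operatorname{Im}G(p,p)}\eta\ll\frac M\eta,\qquad\int_X|F(p,\cdot)|^2\le\frac n\eta.\tag{5}$$

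**Proof of Theorem 1 from Theorem 2.** Taking $z=\lambda+i\eta\in\mathcal D$ in (5) gives
$$\sum_{\lambda_k=\lambda}|\psi_k(x)|^2\ll M\eta\qquad(x\in X).$$
For (a), take $n=\lceil(\log g)^{100}\rceil$ and $\eta=n^{90}/g$. For (b), take $n=\lfloor g^{c_1}\rfloor$ and $\eta=n^{-1/10}$. This proves the sup norm bounds. Integrating over $X$ bounds the multiplicity, and $\|\psi\|_p\le\|\psi\|_\infty^{1-2/p}$ gives the rest. ∎

The remainder of the paper proves Theorem 2. Until the last step, $z\in\mathcal D$ is fixed.

## 3. Counting

Let $\mathcal N_r(p,q)$ be the number of geodesic arcs in $X$ from $p$ to $q$ of length at most $r$. Put
$$\vartheta(r)=g^{-1}+Me^{-\kappa r},\qquad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad w(u,u')=\frac1{\sqrt{1-uu'}}\begin{pmatrix}1&u'\\u&1\end{pmatrix},$$
$$\mathcal B=\{w(u,u')\,a_\ell\,w(u,u')^{-1}:\ |u|,|u'|\le n^{-5},\ L\le\ell\le L+1\}.$$
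In these coordinates Haar measure is a constant times $\sinh^2(\ell/2)(1-uu')^{-2}\,du\,du'\,d\ell$. Thus
$$Z:=\operatorname{vol}\mathcal B/\operatorname{vol}(\Gamma\backslash\mathsf G)\asymp n^{-10}e^L/g .$$

**Lemma 3.** *Let $X\in\mathcal G^+$.*

*(a) $\mathcal N_r(p,q)\ll e^r\vartheta(r)$.*

*(b) Let $\mathcal B'\subset\mathcal B$ be obtained by restricting $(u,u')$ to a square of side at least $e^{-3n^4}$. For every $b\in\mathsf G$,*
$$\#(\Gamma\cap b\mathcal B'b^{-1})=(1+O(e^{-n^4}))\operatorname{vol}\mathcal B'/\operatorname{vol}(\Gamma\backslash\mathsf G).$$

*Proof.* We use the mixing method of Margulis; see [EM]. Let $\varphi\ge0$ be a bump function of integral $1$ at scale $\epsilon\le1$ about the identity. Apply (2) to the periodisations of $\varphi(b_1^{-1}\cdot)$ and $\varphi(b_2^{-1}\cdot)$, and integrate over $b$ in a set $S$. Unfolding gives
$$\sum_{\gamma}\iint\varphi(x_1)\varphi(x_2)1_S(x_1^{-1}b_1^{-1}\gamma b_2x_2)=\frac{\operatorname{vol}S}{\operatorname{vol}(\Gamma\backslash\mathsf G)}+O\Big(M\epsilon^{-O(1)}\int_Se^{-\kappa d(o,bo)}db\Big).$$
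For (a), take $\epsilon=1$ and $S=\{b:d(o,bo)\le r+O(1)\}$.

For (b), take $\epsilon=e^{-4n^4}$. The matrix $e^{-\ell/2}wa_\ell w^{-1}$ is bounded and has the separated eigenvalues $1$ and $e^{-\ell}$. So multiplication on either side by $1+O(\epsilon)$ changes $(u,u',\ell)$ by $O(\epsilon)$. Taking for $S$ the box $\mathcal B'$ enlarged or shrunk by $O(\epsilon)$ bounds the count from above and below. The relative error is $O(e^{-n^4}+gMe^{O(n^4)-\kappa L})=O(e^{-n^4})$. ∎

## 4. The polygon

For an oriented geodesic line $\sigma$, let $H_\sigma$ be the open half-plane on its right. We call this the *outer* side, and the other side *inner*. Let $\nu$ be the unit normal pointing into $H_\sigma$. Let $\omega_q(\sigma)$ be the harmonic measure, seen from $q$, of the ideal boundary of $H_\sigma$, and write $\omega=\omega_o$. Define
$$[U,V]_\sigma=\int_\sigma(U\partial_\nu V-V\partial_\nu U).$$
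For $q\notin\sigma$,
$$\int_\sigma\big(|G_0(q,\cdot)|+|\partial_\nu G_0(q,\cdot)|\big)\ll e^{-d(q,\sigma)/2}\ll\omega_q(\sigma)^{1/2}.\tag{6}$$
This follows from the decay of $G_0$ and, for $q$ close to $\sigma$, from $\int_{\mathbb R} d\,(t^2+d^2)^{-1}dt=\pi$. The part of $\sigma$ at distance at least $r\ge1$ from $q$ contributes $O(e^{-r/2})$. The same bounds hold for $K_0$.

### Markers

The polygon must be compatible with a possible short loop at its centre. A *marker* is an element $h\in\mathsf G$ with $d(o,ho)\le3r_1$ which is either the identity or hyperbolic of translation length at least $1/\log g$. A marker $h\in\Gamma$ is *adapted* if
$$\beta\in\Gamma,\quad d(o,\beta o)\le3r_1+d(o,ho)\quad\Longrightarrow\quad\beta\in\langle h\rangle .$$

If $X\in\mathcal G$, an adapted marker exists. Take $h=1$ if no nontrivial element moves $o$ by at most $3r_1$. Otherwise take a primitive root of such an element and use (G3).

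### Construction

Fix a marker $h$ and $N\in\{n,2n,3n\}$. Choose, measurably in $h$, a new upper half-plane coordinate in which $h$ is a dilation and $o=e^{i\theta}$. Put $y_0=\sin\theta$. Choose $l=l(h)\in[y_0/2n,\,y_0/n]$ so that the translation length of $h$ is an integer multiple of $l$.

The *blocks* are the boundary intervals $\pm[e^{kl},e^{(k+1)l}]$, $k\in\mathbb Z$. They are permuted freely by $\langle h\rangle$. In the variable $t=\log|\xi|$, harmonic measure from $o$ has density
$$\frac{y_0}{2\pi(\cosh t\mp\cos\theta)}\le\min\Big(\frac1{\pi y_0},\frac{y_0}{\pi t^2}\Big).$$
So the $k$-th blocks have measure $O(\min(1/n,\,n/k^2))$.

*Retain* the blocks of measure at least $n^{-2}$. There are at most $n^2$ of them. Since the density decreases in $|t|$, the other blocks form at most two arcs. Their total measure is $O(\sum_k\min(n^{-2},n/k^2))=O(n^{-1/2})$.

We have $|o-\xi|\ge y_0|\xi|$, and $q\mapsto\log|q-\xi|$ is $1$-Lipschitz for the hyperbolic metric. Hence a block $J$ with midpoint $\xi_J$ satisfies
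$$|J|\ll n^{-1}e^{d(o,q)}|q-\xi_J|\qquad(q\in\mathbb H).\tag{7}$$

Divide each retained block $J$ into $N$ intervals $I$ of equal Euclidean length, with midpoints $\xi_I$. Put $\rho_J=(1-n^{-4})|J|/2N$. Let $b_I\in\mathsf G$ send $p$ to the point with new coordinate $\xi_I+\rho_J\frac{p-1}{p+1}$. Then $b_{h^kI}=h^kb_I$ whenever both are defined.

Choose representatives $I_1,\dots,I_m$ of these intervals modulo $\langle h\rangle$, and put $\mathcal B_j=b_{I_j}\mathcal Bb_{I_j}^{-1}$. Note that $m\le3n^3$.

Let $\gamma_j\in\mathcal B_j$ for $1\le j\le m$. Write
$$\gamma_j=\hat b_ja_{\ell_j}\hat b_j^{-1},\qquad\hat b_j=b_{I_j}w(u_j,u_j'),\qquad\sigma_0(t)=ie^t,\qquad\sigma_j(t)=\hat b_j\sigma_0(t).$$
The lines $h^k\sigma_j$, $1\le j\le m$, are called *central*. Each spans a subinterval of the interior of $h^kI_j$ that omits a fraction $O(n^{-4})$ of it. The central lines over retained blocks are the *sides*. Let $\Sigma_j$ be the set of sides that are translates of $\sigma_j$.

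The construction and (7) give the following.

* **(P1)** The closed outer half-planes of the central lines are pairwise disjoint, and lie at distance at least $\log n-O(1)$ from $o$.
* **(P2)** There are at most $3n^3$ sides. Each satisfies $n^{-3}\ll\omega(\sigma)\ll n^{-2}$ and $d(o,\sigma(0))\le3\log n+O(1)$. In particular $|\Sigma_j|\ll M$.
* **(P3)** The sides can be completed to an ideal polygon $\Pi\ni o$ by adding lines $\sigma'$ with $\sum\omega(\sigma')^{1/2}\ll n^{-1/4}$.

In (P3), the discarded blocks contribute $O(n^{-1/4})$, and the gaps contribute $O(n^{-2}\sum\omega(\sigma)^{1/2})=O(n^{-1/2})$.

### The free kernel on a side

Put $P(p)=\operatorname{Im}\frac{p-1}{p+1}$, so that $P(\sigma_0(t))=1/\cosh t$. For a side $\sigma=h^k\sigma_j$ over $I\subset J$ and for $q\in B(o,D)$, set
$$\hat b_\sigma=h^k\hat b_j,\qquad A_\sigma(q)=c(s)\Big(\frac{4\rho_J\operatorname{Im}q}{|q-\xi_J|^2}\Big)^s,$$
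using the new coordinate for $q$. Then, for $p\in\sigma_0$,
$$G_0(q,\hat b_\sigma p)=A_\sigma(q)P(p)^s\big(1+O(n^{-1/2})\big),\tag{8}$$
and the gradient of the relative error is also $O(n^{-1/2})$.

Indeed, the left side equals $G_0(q^*,b_Ip)$, where $q^*=b_Iw(u_j,u_j')^{-1}b_I^{-1}q$. We have $d(q,q^*)\ll n^{-5}e^{d(q,b_Io)}\ll n^{-3/2}$. Now (8) follows by inserting (7) into (3).

Define $C_j(q)=\sum_{\sigma\in\Sigma_j}A_\sigma(o)A_\sigma(q)$. Each summand is $O(n^{1/4}\omega(\sigma))$, so
$$\sum_j|C_j(q)|\ll n^{1/4},\qquad\max_j|C_j(q)|\ll Mn^{-7/4}.\tag{9}$$
Each retained block carries $N$ sides, and $\rho_J$ is proportional to $1/N$. Therefore
$$N^{2s-1}\sum_jC_j(q)\ \text{ is independent of }N.\tag{10}$$

Finally, when $X\in\mathcal G$ and $\|F\|_\infty\le\delta$, define a function on $\Gamma\backslash\mathsf G$ by
$$\Phi(b)=\big[P^s,\ p\mapsto[P^s,F(b\,\cdot\,,bp)]_{\sigma_0}\big]_{\sigma_0},$$
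and let $\bar\Phi$ be its mean value. By (4) and $\int e^{-|t|/2}\min(1,\epsilon e^{|t|})\,dt\ll\epsilon^{1/2}$,
$$|\Phi|\ll\delta,\qquad|\Phi(bb')-\Phi(b)|\ll\delta\|b'-1\|^{1/2}.\tag{11}$$

## 5. Random sides

A unit tangent vector $v$ at $x\in X$ determines $\Gamma\subset\mathsf G$, by requiring the upward vector at $o$ to project to $v$. Fix $X\in\mathcal G$ with $\|F\|_\infty\le\delta$, a vector $v$, an adapted marker $h$, and a point $y\in X$ lying on no closed geodesic.

Choose $\gamma_j\in\Gamma\cap\mathcal B_j$ uniformly and independently. Let $c_j$ be the projection of $\sigma_j$ to $X$, and let $\mathcal C=\bigcup_jc_j$. Its length is $O(n^8)$. Independently, choose $\tau_1,\dots,\tau_m$ i.i.d. with the triangular density $n^{-4}(1-n^{-4}|\tau|)_+$.

For $\Psi\ge0$ on $X$ or $X\times X$, let $\Psi^\sharp$ be the integral of its lift over the ball of radius $2$ about each argument. Write $\langle t\rangle=\operatorname{dist}(t,L\mathbb Z)$.

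**Lemma 4.** *For $|t|,|t'|\le L/2+1$,*
$$\mathbb E\,\Psi^\sharp(c_j(t))\ll n^{16}\vartheta(|t|)\int_X\Psi.\tag{12}$$
*If $\Psi$ is symmetric on $X\times X$ and $\langle t-t'\rangle\ge10$, then*
$$\mathbb E\,\Psi^\sharp(c_j(t),c_j(t'))\ll n^{16}\vartheta(\langle t-t'\rangle/2)\,\sup_p\int_X\Psi(p,\cdot).\tag{13}$$

*Proof.* Write $r^+=r+3\log n+O(1)$. Suppose $t\ge0$; the other case is symmetric. A point of $B(\sigma_j(t),2)$ is within $t^+$ of $o$ and within $(L-t)^+$ of $\gamma_jo$. So the expectation in (12) is
$$\ll Z^{-1}\int_X\mathcal N_{t^+}(x,q)\,\mathcal N_{(L-t)^+}(q,x)\,\Psi(q)\,dq.$$
Now apply Lemma 3(a), noting that $\vartheta(L/3)\le2/g$.

For (13), the parameters $0,t,t'$ cut $c_j$ into three arcs. Up to $O(1)$, their lengths are deterministic numbers $l_1,l_2,l_3$ with sum $L$, where $l_2$ belongs to the arc joining $t$ to $t'$. As before, the expectation is
$$\ll Z^{-1}\iint\mathcal N_{l_1^+}(x,p)\,\mathcal N_{l_2+O(1)}(p,q)\,\mathcal N_{l_3^+}(q,x)\,\Psi(p,q)\,dp\,dq.$$
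By symmetry assume $l_1\le l_3$. Apply Lemma 3(a) to the last two factors, and use $\int_X\mathcal N_r(x,p)\,dp\ll e^r$ for the first. One of $l_2,l_3$ is at least $L/3$, and both are at least $\langle t-t'\rangle/2$. This gives (13). ∎

**Lemma 5.** *With probability $1-o(1)$, the tuple $(\gamma_j)$ has the following properties. We then call it* admissible.

* **(A1)** *The $\gamma_j$ are primitive, and the $c_j$ are simple and pairwise disjoint. A geodesic leaving $\mathcal C$ to the outer side travels more than $W$ before meeting $\mathcal C$ again.*
* **(A2)** *The ball $B(o,D)$ lies in one component $\widetilde Y$ of the complement of the lifts of $\mathcal C$. This component is $h$-invariant, and $\sigma_1,\dots,\sigma_m$ are boundary lines of it.*
* **(A3)** *For $r_1\le|t|\le\ell_j/2$, the ball $B(\sigma_j(t),W)$ contains no lift of $y$ and meets no lift of $\mathcal C$ other than $\sigma_j$.*
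* **(A4)** *For $T\le|t|\le\ell_j/2$, the derivatives of $F$ of orders $0,1,2$ are $O(\delta^2)$ at $(c_j(t),q)$ in each of these cases: $q=y$; $q\in c_k$ with $k\ne j$; $q=c_j(t')$ with $|t'|\le\ell_j/2$ and $\langle t-t'\rangle\ge T$.*

*Proof.* Parameters on $c_j$ are taken in $[-\ell_j/2,\ell_j/2]$. Consider two events.

(i) For some $j$ and some $|t|\ge r_1$, the point $c_j(t)$ has injectivity radius at most $r_0$, or is within $W$ of one of the following: $y$, the projection of $[o,ho]$, or some $c_k$ with $k\ne j$.

(ii) For some $j$ and some $t,t'$ with $\langle t-t'\rangle\ge r_0$, we have $d_X(c_j(t),c_j(t'))\le W$.

For (i), condition on the $\gamma_k$ with $k\ne j$. Apply (12) at integer times to the indicator of the $3$-neighbourhood of the set to be avoided. By (G4), this neighbourhood has area $O(n^8e^W+e^{4r_0})=O(e^{4r_0})$. So (i) has probability $O(n^{24}e^{4r_0}\vartheta(r_1))=o(1)$. Similarly, (13) with $\Psi=1_{d\le W+5}$ shows that (ii) has probability $O(n^{29}e^W\vartheta(r_0/2))=o(1)$.

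Assume that neither event occurs. Suppose
$$d(\sigma_j(t),\beta\sigma_k(t'))\le W,\qquad\beta\in\Gamma,\qquad k\ne j\ \text{ or }\ \beta\notin\langle\gamma_j\rangle .$$
We claim that $|t|,|t'|<r_1$. If, say, $|t|\ge r_1$, then $k=j$ by (i), and $\langle t-t'\rangle<r_0$ by (ii). Some element of $\beta\langle\gamma_j\rangle$, necessarily nontrivial, then moves $\sigma_j(t)$ by at most $W+r_0+1\le2r_0$. This is excluded by (i), which proves the claim.

It follows that $d(o,\beta o)\le3r_1$, so $\beta\in\langle h\rangle$. Hence $\sigma_j$ and $\beta\sigma_k$ are distinct central lines, and their closed outer half-planes are disjoint. This proves (A1) and (A3).

Next suppose that $\beta\sigma_j(t)\in B(o,W)\cup[o,ho]$. By (i), $|t|<r_1$. So $d(o,\beta o)\le3r_1+d(o,ho)$, and $\beta\sigma_j$ is central. By (P1) and convexity, no central line meets $B(o,D)$, $[o,ho]$ or any segment $[o,\sigma_k(0))$. So no lift of $\mathcal C$ meets these sets, which gives (A2).

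For (A4), apply Lemma 4 to $|F|^2$. In the first two cases we condition on the second point and use (12), and in the third we use (13). By (5) and $\vartheta(T/3)\le2/g$, at each of the $O(n^{16})$ relevant pairs with integer parameters,
$$\mathbb E\,(|F|^2)^\sharp\ll n^{17}/(g\eta)\le n^{-73}.$$
By Markov's inequality, all these local integrals are at most $\delta^4=n^{-52}$ with probability $1-O(n^{-5})$. Elliptic estimates then give (A4). ∎

**Lemma 6.** $\ \mathbb E\,\Phi(\hat b_ja_{\tau_j})=\bar\Phi+O(\delta/n)$.

*Proof.* Partition the range of $(u,u')$ into squares of side between $e^{-3n^4}$ and $e^{-2n^4}$. By (11), for $|\tau|\le n^4$ the function $\Phi(b_{I_j}w(u,u')a_\tau)$ varies by $O(\delta e^{-n^4/2})$ on each square. By Lemma 3(b), we may therefore replace the law of $(u_j,u_j')$ by the density proportional to $(1-uu')^{-2}$.

Haar measure in the coordinates $w(u,u')a_t$ is proportional to $(1-uu')^{-2}du\,du'\,dt$. So, up to $O(1/n)$ in total variation, the law of $\hat b_ja_{\tau_j}$ becomes a mixture of right translates by $a_k$, $|k|\ge T$, of normalised Haar measure on
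$$\{b_{I_j}w(u,u')a_t:\ |u|,|u'|\le n^{-5},\ 0\le t\le1\}.$$
Mollify this measure and $\Phi$ at scale $n^{-6}$. By (11), the cost is $O(\delta/n)$. The resulting Sobolev norms are $g^{O(1)}$, so (2) gives $\bar\Phi$ up to a further error $g^{O(1)}e^{-\kappa T}\ll\delta/n$. ∎

## 6. The effect of twisting

Let $(\gamma_j)$ be admissible, and let $Y$ be $X$ cut along $\mathcal C$. Let $X'=X_\tau$ be obtained by regluing $Y$ with a twist of length $\tau_j$ along each $c_j$. Primes denote objects on $X'$.

The data $v,y$ live on $Y$, hence also on $X'$. We identify both universal covers with $\mathbb H$ using $v$. They then share the region $\widetilde Y$ and its stabiliser.

For $\sigma\in\Sigma_j$, put $\Theta_\sigma=\hat b_\sigma a_{\tau_j}\hat b_\sigma^{-1}$. We fix the sign of the twist so that $\Theta_\sigma$ carries the region across $\sigma$ in the cover of $X'$ to the corresponding region in the cover of $X$.

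**Lemma 7.** *$X_\tau\in\mathcal G^+$ for every $\tau\in\mathbb R^m$.*

*Proof.* Fix $q\in\mathbb H$. We claim that all $\beta\in\Gamma'$ with $d(q,\beta q)\le2R$ stabilise a common component of the complement of the lifts of $\mathcal C$.

This is clear if no lift is within $2R$ of $q$. Otherwise choose $q'$ on a lift $\sigma$ with $d(q,q')\le2R$. For $\beta\ne1$, the segment $[q',\beta q']$ has length at most $6R<W$. It does not lie in $\sigma$, since $\ell_j\ge L$. The last assertion of (A1) is a property of $Y$, so it also holds on $X'$. Hence the segment leaves both $\sigma$ and $\beta\sigma$ to their inner sides and crosses no lift. So $\beta$ stabilises the component on the inner side of $\sigma$, proving the claim.

The stabiliser of a component is conjugate in $\mathsf G$ to a subgroup of $\Gamma$. Thus $X'$ satisfies (G2), and balls of radius $R$ contain $O(M)$ points of any $\Gamma'$-orbit.

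Suppose $X'$ has a normalised eigenfunction $\psi$ with $0<\lambda<1/1000$. We average over balls, as in [GLST]. The spherical function of eigenvalue $\lambda$ is at least $e^{-r/4}$ at radius $r$. So
$$e^{3R/4}|\psi(q)|\ll\Big|\int_{B(q,R)}\psi\Big|\ll M^{1/2}e^{R/2},$$
and $\|\psi\|_\infty\ll n^{-24}$.

The unit neighbourhood of $\mathcal C$ has area $O(n^8)$. Therefore $\min(1,d(\cdot,\mathcal C))\,\psi$ defines a Lipschitz function on $X$ with norm $1-o(1)$, integral $o(1)$ and energy at most $\lambda+o(1)$. This contradicts (G1). ∎

Let $\mathcal Y_0$ be the set of lifts of $y$ in $B(o,D)$. It has $O(M)$ elements, and by (A2) it is unchanged by twisting. Call an index $j$, and the sides in $\Sigma_j$, *regular* if $|\tau_j|\ge10T$.

**Lemma 8.** *Suppose that $|\tau_j|\le n^4$ for all $j$, and that at most $\log g$ indices are not regular. If $X'\in\mathcal G$ and $\|F'\|_\infty\le\delta$, then*
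$$F'(x,y)=\sum_{q\in\mathcal Y_0}\sum_{j=1}^mC_j(q)\,\Phi(\hat b_ja_{\tau_j})+O(\delta Mn^{-1/8}).$$

*Proof.* Put $\phi=G_0(o,\cdot)$.

**Step 1: Green's formula on the polygon.** Apply Green's formula to $\phi$ and $F'(\cdot,y)$ on $\Pi$. The interior error is $O(n^3\cdot n^{-49})$, since $\Pi$ has area $O(n^3)$. Each boundary line contributes $O(\delta\,\omega(\sigma)^{1/2})$ by (4) and (6). By (P2) and (P3),
$$F'(x,y)=\sum_{\sigma\text{ regular}}[\phi,F'(\cdot,y)]_\sigma+O(\delta n^{-1/4}).\tag{14}$$

**Step 2: an outgoing source.** Fix a regular side $\sigma\in\Sigma_j$. Let $\chi_\sigma$ be a fixed smooth function of the signed distance $r$ into $H_\sigma$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Put
$$\alpha_\infty=(\Delta-z)(\chi_\sigma\phi),\qquad\alpha=\chi(d(o,\cdot)-R)\,\alpha_\infty .$$
Both are supported in the strip $1\le r\le2$. They satisfy $\|\alpha_\infty\|_1\ll1$ and $\|\alpha-\alpha_\infty\|_1\ll n^{-50}$.

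Since $\chi_\sigma\phi\in L^2$, we have $G_0\alpha_\infty=\chi_\sigma\phi$, which vanishes for $r\le1$. Also $G_0-K_0=O(n^{-50})$ in $C^1$. Hence
$$|K_0\alpha|+|\nabla K_0\alpha|\ll n^{-50}\quad\text{on }\mathbb H\setminus H_\sigma.\tag{15}$$
Green's formula on $H_\sigma$, applied with $(1-\chi_\sigma)\phi$, gives
$$\int\alpha U=[\phi,U]_\sigma+O(n^{-49})\tag{16}$$
whenever $\|U\|_{C^1}\ll1$ and $\|(\Delta-z)U\|_\infty\ll n^{-49}$.

Regard $\alpha$ as a function on the cover of $X'$. Both $\alpha$ and $K_0\alpha$ are supported in $B(\sigma(0),4R)$. By (A3) at $t=\tau_j$, the half-ball $H_\sigma\cap B(\sigma(0),W)$ meets no lift of $\mathcal C$ or of $y$. So $\alpha$ pushes forward to a function on $Y$, still denoted $\alpha$. On $X$ it is the push-forward of $\alpha\circ\Theta_\sigma^{-1}$.

By (15) and (1), $K'\alpha(y)=O(n^{-49})$. Likewise $K\alpha$ and its gradient are $O(n^{-49})$ on $\mathcal C\cup\{y\}$. Together with (16), this gives
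$$G'\alpha(y)=[\phi,F'(\cdot,y)]_\sigma+O(n^{-49}),\tag{17}$$
and, in $C^1$ at the points of $\mathcal C\cup\{y\}\subset X$,
$$G\alpha=\mathcal E+O(n^{-49}),\qquad\text{where }\ \mathcal E(q)=[\phi,F(\Theta_\sigma\,\cdot\,,q)]_\sigma.\tag{18}$$

We have $\|\mathcal E\|_{C^1}\ll\delta\,\omega(\sigma)^{1/2}$. Call $c_j([\tau_j-2T,\tau_j+2T])$ the *window*. In the integral defining $\mathcal E$, the range $|t|>T$ contributes $O(e^{-T/3})$. So (A4) shows that
$$|\mathcal E|+|\nabla\mathcal E|\ll\delta^2\quad\text{at }y\text{ and on }\mathcal C\text{ outside the window}.\tag{19}$$

**Step 3: Green's formula on $Y$.** Let $U=G\alpha$ and $V=G'(\cdot,y)$, and let $\mathbf n$ be the outward normal of $Y$. Then
$$G'\alpha(y)=U(y)+\int_{\partial Y}(U\partial_{\mathbf n}V-V\partial_{\mathbf n}U).$$
By (1), (4) and (6), each unit segment of $\partial Y$ contributes $O(M)$ to $\int(|V|+|\partial_{\mathbf n}V|)$. By (18) and (19), at a total cost $O(\delta^2Mn^8)$ we may therefore drop $U(y)$, restrict the integral to the two copies of the window, and replace $U$ by $\mathcal E$ and $V$ by $K'(\cdot,y)$.

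In the cover of $X'$, the inner half of $B(\sigma(t),W)$ comes from the ball about $c_j(t)$, and the outer half comes from the ball about $c_j(t+\tau_j)$. By (A3), this ball contains no lift of $y$ if $|t|$ and $|t+\tau_j|$ both lie in $[r_1,L/2]$.

The inner copy of the window corresponds to $|t-\tau_j|\le2T$. There $|t|\ge8T$ and $|t+\tau_j|\ge18T$, so it contributes nothing.

The outer copy corresponds to $|t|\le2T$, and only $|t|\le r_1$ contributes. So only the set $\mathcal Y$ of $\Gamma'$-lifts of $y$ in $B(o,2r_1)$ matters, and $|\mathcal Y|\ll M$ by (1). For $q\in\mathcal Y$, the kernel $K_0(q,\cdot)$ vanishes near $\sigma(t)$ when $|t|>2T$. We may thus integrate over all of $\sigma$, and then replace $K_0$ by $G_0$ at a cost $O(n^{-49})$.

On the outer copy $\mathbf n=-\nu$. With (17), we obtain
$$[\phi,F'(\cdot,y)]_\sigma=\sum_{q\in\mathcal Y}S_\sigma(q)+O(\delta^2Mn^8),\qquad S_\sigma(q)=[G_0(q,\cdot),\mathcal E\circ\Theta_\sigma]_\sigma.\tag{20}$$
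Summed over all sides, the errors are $O(\delta^2Mn^{11})=O(\delta Mn^{-2})$.

**Step 4: summation.** By (6), $|S_\sigma(q)|\ll\delta\,\omega(\sigma)^{1/2}\omega_q(\sigma)^{1/2}$.

Let $q\in\mathcal Y\setminus\mathcal Y_0$. The perpendicular bisector of $[o,q]$ cuts the ideal circle into two arcs. One has harmonic measure $O(e^{-D/2})$ from $o$, and the other has harmonic measure $O(e^{-D/2})$ from $q$. At most two sides straddle the cut. Cauchy–Schwarz on each arc gives
$$\sum_\sigma|S_\sigma(q)|\ll\delta(e^{-D/4}+n^{-1})\ll\delta n^{-1/8}.$$

Let $q\in\mathcal Y_0$. Applying (8) to both $o$ and $q$ gives
$$S_\sigma(q)=A_\sigma(o)A_\sigma(q)\big(\Phi(\hat b_ja_{\tau_j})+O(\delta n^{-1/2})\big).$$
Here we used $\Theta_\sigma\hat b_\sigma=h^k\hat b_ja_{\tau_j}$ and $h\in\Gamma$. By (9), these errors sum to $O(\delta n^{-1/4})$. Adding the main terms for the non-regular indices costs less than this. Inserting these estimates into (14) and (20) proves the lemma. ∎

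## 7. Resampling

Let $\Omega$ be the space of quadruples $(X,v,y,h)$, where $h\in\Gamma$ is a marker. Let $\mu$ be the measure given by $\mathbb P_g$ in $X$, normalised volume in $v$ and $y$, and counting measure in $h$. We ignore the null sets where $y$ lies on a closed geodesic or $X$ has a nontrivial automorphism. Put
$$Q_N=\sum_{q\in\mathcal Y_0}\sum_jC_j(q).$$
For $\varphi_0\in\mathbb C$, let $\mathcal A=\mathcal A(N,\varphi_0)\subset\Omega$ be the set where $X\in\mathcal G$, $h$ is adapted, and
$$\|F\|_\infty\le\delta,\qquad|\bar\Phi-\varphi_0|\le\delta/n,\qquad|F(x,y)-Q_N\varphi_0|>\delta n^{-1/10}.$$

**Proposition 9.** $\ \mu(\mathcal A)\le g^{-90}$.

*Proof.* **An invariant measure.** A *configuration* is a point of $\Omega$ together with primitive elements $\gamma_j\in\Gamma\cap\mathcal B_j$, $1\le j\le m$, such that:

* the $c_j$ are simple, pairwise disjoint, and avoid $x$ and $y$;
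* $h$ and all the $\gamma_j$ stabilise the component $\widetilde Y$ containing $o$.

Give configurations the measure $\hat\mu$ obtained from $\mu$ by weighting each tuple $(\gamma_j)$ by $Z^{-m}$. Here $m=m(h,N)$.

Twisting changes neither the cut surface $Y$, nor $v$ and $y$, nor the stabiliser of $\widetilde Y$ as a subgroup of $\mathsf G$. In particular it preserves $h$, the sets $\mathcal B_j$ and the elements $\gamma_j$. A full twist returns the same configuration. So $(\mathbb R/\mathbb Z)^m$ acts on the configurations with $m$ curves, by twisting through fractions of the lengths $\ell_j$.

This action preserves $\hat\mu$. To see this, fix the topological type of the ordered oriented multicurve $(c_j)$. The sum over multicurves of that type unfolds the integral over $\mathcal M_g$ to an integral over Teichmüller space modulo the stabiliser of the multicurve. There the twists preserve volume, by Wolpert's theorem. The remaining data, and their volume or counting measures, depend only on $Y$.

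**A random twist leaves $\mathcal A$.** Fix a point of $\mathcal A$, and choose $(\gamma_j,\tau_j)$ as in Section 5. The variables $\Phi(\hat b_ja_{\tau_j})$ are independent and $O(\delta)$. By (9), $\sum_j|C_j(q)|^2\ll Mn^{-3/2}$. Lemma 6 and Hoeffding's inequality show that, outside probability $O(Me^{-\sqrt n})$,
$$\sum_{q\in\mathcal Y_0}\sum_jC_j(q)\Phi(\hat b_ja_{\tau_j})=Q_N\varphi_0+O(\delta Mn^{-1/4}).$$
The probability that more than $\log g$ indices are not regular is at most $(20Tmn^{-4})^{\log g}$. These two exceptional probabilities sum to less than $g^{-101}$.

Outside these events, if $(\gamma_j)$ is admissible, then $(X_\tau,v,y,h)\notin\mathcal A$. Otherwise Lemma 8 would apply and give
$$|F'(x,y)-Q_N\varphi_0|\ll\delta Mn^{-1/8}=o(\delta n^{-1/10}).$$
Since $Q_N$ is unchanged by the twist, this contradicts the definition of $\mathcal A$.

Let $\mathcal A_*$ be the set of admissible configurations over $\mathcal A$ for which
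$$\mathbb P_\tau\big((X_\tau,v,y,h)\in\mathcal A\big)\le g^{-100}.$$
By Lemma 5 and Markov's inequality, a proportion $1-o(1)$ of the tuples over each point of $\mathcal A$ belongs to $\mathcal A_*$. By Lemma 3(b), there are $(1+o(1))Z^m$ tuples. Hence
$$\mu(\mathcal A)\le2\hat\mu(\mathcal A_*).\tag{21}$$

**Averaging over orbits.** Consider a torus orbit meeting $\mathcal A_*$, with its Haar probability measure. Let $a$ be the measure of $\mathcal A_*$ in this orbit. Let $\mathcal P$ be convolution with the law of $\tau$ on $\prod_j\mathbb R/\ell_j\mathbb Z$. The triangular density has nonnegative Fourier transform, so
$$a^2\le\langle1_{\mathcal A_*},\mathcal P1_{\mathcal A_*}\rangle\le g^{-100}a .$$
Thus $a\le g^{-100}$. By Lemma 7, the whole orbit lies over $\mathcal G^+$. Invariance of $\hat\mu$ now gives
$$\hat\mu(\mathcal A_*)\le g^{-100}\,\hat\mu(X\in\mathcal G^+).$$
For $X\in\mathcal G^+$, Lemma 3 bounds the number of markers by $O(Me^{3r_1})$, and the number of tuples for each marker by $2Z^m$. So $\hat\mu(X\in\mathcal G^+)\le g$. With (21), this proves the proposition. ∎

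## 8. Proof of Theorem 2

**A forbidden range.** We first show that, for each $z\in\mathcal D$,
$$\mathbb P_g\big(X\in\mathcal G,\ \ \delta/2\le\|F_z\|_\infty\le\delta\big)\le g^{-80}.\tag{22}$$

Let $X$ lie in this event. By (4) and (G2), we have $|F(x,y)|\ge\delta/4$ on a set of pairs $(v,y)$ of normalised measure at least $g^{-3}$. For each such pair choose an adapted marker $h$. By (11), there is $\varphi_0$ in a fixed set of $O(n^2)$ complex numbers with $|\bar\Phi-\varphi_0|\le\delta/n$.

We claim that $(X,v,y,h)\in\mathcal A(N,\varphi_0)$ for some $N\in\{n,2n,3n\}$. Suppose not. By (10), $Q_{kn}=k^{1-2s}Q_n$, and therefore
$$|1-k^{1-2s}|\,|F(x,y)|\le2\delta n^{-1/10}\qquad(k=2,3).$$
The entire functions $(1-2^{-w})/w$ and $(1-3^{-w})/w$ have no common zero, because $\log2/\log3$ is irrational. Since $s$ is bounded,
$$\max_{k=2,3}|1-k^{1-2s}|\gg|2s-1|=2|z-\tfrac14|^{1/2}\ge n^{-1/20}.$$
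So $|F(x,y)|\ll\delta n^{-1/20}$, a contradiction. This proves the claim.

By Proposition 9, the probability in (22) is therefore $O(g^3n^2g^{-90})$, which proves (22).

**Continuity.** On the top edge $\eta=\eta_0$ we have $\operatorname{Re}s\ge\frac32$, so $G$ is the absolutely convergent periodisation of $G_0$. For $X\in\mathcal G$, the bound $\mathcal N_r\ll Me^r$ gives $\|F_z\|_\infty\ll Me^{-R/2}=o(\delta)$ there.

Next, $F(\cdot,q)=-(\Delta-z)^{-1}f(\cdot,q)$. By (1), (3) and local elliptic estimates,
$$\|f(\cdot,q)\|_2\ll M^{1/2},\qquad\|\partial_zf(\cdot,q)\|_2\ll RM^{1/2}\eta^{-1/2},\qquad\|(\Delta-z)^{-1}\|_{L^2\to L^\infty}\ll M^{1/2}\eta^{-1}.$$
Thus $\|\partial_zF\|_\infty\ll RM\eta^{-2}\le g^2$ on the rectangle $0\le E\le E_0$, $n^{90}/g\le\eta\le\eta_0$.

Take a $g^{-4}$-net of $\mathcal D$ with $O(g^8)$ points. Suppose $\|F_z\|_\infty>\delta$ somewhere in $\mathcal D$. By connectedness it equals $3\delta/4$ somewhere, so it lies in $[\delta/2,\delta]$ at a net point. A union bound using (22) proves Theorem 2, and with it Theorem 1. ∎
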